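# Kinetic Limit for Wave Propagation without Randomness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a harmonic crystal in dimension $d\ge2$ whose masses are modulated by $\sqrt\varepsilon\,\xi_y$. The bounded field $\xi$ need not be random. It is only required to satisfy three estimates, which involve at most four sites at a time. For almost every smooth dispersion relation we prove that, on the space-time scale $\varepsilon^{-1}$, the Wigner function of the wave emitted from a typical site converges to the solution of a linear Boltzmann equation. The collision kernel is determined by the diffraction measure of $\xi$. The theorem covers $\xi_y=\cos(2\pi\sqrt2\,|y|^2)$, the Thue–Morse pattern, and every bounded, centred, stationary field with summable second and fourth cumulants.

## 1 Introduction

Waves in a weakly inhomogeneous medium are routinely described by a transport equation. The recipe is the same for lattice vibrations, seismic waves, light and electrons. One inserts the diffraction pattern of the medium into the golden rule and obtains the collision rates of a linear Boltzmann equation [21]. Consider a crystal with displacements $u_y$ and elastic couplings $\alpha$,
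$$
(1+\sqrt\varepsilon\,\xi_y)^{-2}\,\ddot u_y=-\sum_{y'}\alpha(y-y')u_{y'},\qquad y\in\mathbb Z^d. \tag{1.1}
$$
Let $\omega=\hat\alpha^{1/2}$ and let $S$ be the diffraction measure of $\xi$. The prediction for the Wigner function on the scale $\varepsilon^{-1}$ is
$$
\partial_tW+\frac{\nabla\omega(k)}{2\pi}\cdot\nabla_xW=2\pi\omega(k)^2\!\int\! S(dq)\,\delta\big(\omega(k+q)-\omega(k)\big)\big(W(x,k+q)-W(x,k)\big). \tag{1.2}
$$

Equation (1.2) depends only on the pair correlation of the medium, but its derivations use far more. Lukkarinen and Spohn [16] proved it for independent, identically distributed $\xi_y$ in $d=3$, following work on the random Schrödinger equation by Spohn [22] and by Erdős and Yau [7]. For self-averaging in the latter model see [4]. These proofs evaluate correlations of every order. Later work reaches diffusive times [3, 6, 14], and recent preprints address fixed disorder [8, 19]. In all of them the medium is built from independent or Gaussian variables.

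Much less is known when the medium is not random. Griffin and Marklof [12] treat a periodic potential at low density, conditionally on a hypothesis of Berry–Tabor type, and find a limit other than the Boltzmann equation. The periodic weak coupling problem is studied in [13]. Griffin [11] obtains the Boltzmann equation for general configurations of scatterers after adding damping. For classical particles see [18]. We know of no derivation of (1.2) for undamped waves in a medium given by a formula. Yet Van Hove [23], who introduced the weak coupling limit, argued from the structure of the perturbation alone. His purpose was to dispense with Pauli's assumption that phases are randomized again and again.

We will show that, for a generic crystal, the medium needs neither independence nor mixing. The decisive hypothesis is a bound on its local Gowers $U^2$ norm [10], that is, on the sum of $\xi_y\xi_{y+n}\xi_{y+n'}\xi_{y+n+n'}$ over parallelograms. Thus there are time-independent, translation invariant couplings for which (1.1) with $\xi_y=\cos(2\pi\sqrt2|y|^2)$ has the same kinetic limit as isotope disorder. For the Thue–Morse pattern we obtain (1.2) with a singular continuous $S$.

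The mechanism is as follows. Divide the Brillouin zone into small cells. The frequency of a cell is conjugate to the time the wave has spent in it, and this time can only grow. If the frequencies are generic, the past evolution can therefore be correlated with a future collision between two cells only through histories which have already visited both. Such histories carry little weight when the scattering is diffuse. This argument needs almost no information about the past, so correlations of high order never appear.

Several ideas come from elsewhere. The liberating effect of random phases is known in operator algebras and random matrix theory [1, 20]. Generic parameters enter the derivation of the wave kinetic equation in [5]. Our remainder estimates use the dyadic argument of rough path theory [17], which was applied to weak coupling limits in [13]. Self-averaging is obtained by a form of velocity averaging [9].

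## 2 Main result

### 2.1 Discrete wave equation

Let $d\ge2$, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $e(t)=e^{2\pi it}$, $\langle s\rangle=(1+|s|^2)^{1/2}$ and $\lambda=\sqrt\varepsilon$. On the torus, $|k|$ is the distance to the origin. We set $\hat\psi(k)=\sum_ye(-k\cdot y)\psi_y$. Functions on $\mathbb T^d$ act on $\ell_2(\mathbb Z^d)$ as Fourier multipliers, and functions on $\mathbb Z^d$ act by multiplication. In particular this applies to
$$
e_n(k)=e(n\cdot k),\qquad m_q(y)=e(q\cdot y).
$$

A *dispersion relation* is a smooth, even, strictly positive function $\omega$ on $\mathbb T^d$. As in [16], a solution of (1.1) is encoded in the wave field
$$
\psi(t)=\tfrac12\big(\omega u(t)+i(1+\lambda\xi)^{-1}\dot u(t)\big).
$$
Its squared norm is half the conserved energy. Every $\psi\in\ell_2$ is the initial value of exactly one solution. We write $\psi^z(t)$ for the wave with initial value $\psi(\cdot-z)$.

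### 2.2 Wigner function, medium, and dispersion relation

Let $J$ be a Schwartz function on $\mathbb R^d\times\mathbb T^d$, with Fourier transform $\hat J$ in the first variable. The Wigner function is defined by
$$
\langle J,W^\varepsilon[\psi]\rangle=\int dp\int dk\;\hat J(p,k)^*\,\hat\psi(k-\tfrac12\varepsilon p)^*\,\hat\psi(k+\tfrac12\varepsilon p).
$$

**Assumption 2.1 (Medium).** *The $\xi_y$ are real and uniformly bounded. They may be deterministic, in which case $\mathbb E$ is to be omitted, or random. There are $\Gamma:\mathbb Z^d\to\mathbb R$, $0<\beta<1$ and $C$ such that, for all $r\ge1$, all boxes $Q\subset\mathbb Z^d$ with sides at most $r$, and all $n\in\mathbb Z^d$:*

(M1) $\ \mathbb E\big|\sum_{y\in Q}\xi_y\big|^2\le Cr^{2d-1-\beta}$;

(M2) $\ \mathbb E\big|\sum_{y\in Q}(\xi_y\xi_{y+n}-\Gamma(n))\big|^2\le C\langle n\rangle^2r^{2d-\beta}$;

(M3) $\ \mathbb E\int dq\,\big|\sum_{y\in Q}\xi_ye(q\cdot y)\big|^4\le Cr^{3d-1-\beta}$.

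Condition (M3) is the bound on the $U^2$ norm. The trivial estimate is $r^{3d}$, and independent variables give $r^{2d}$. By (M2), $\Gamma$ is positive definite, so $\Gamma(n)=\int e(n\cdot q)S(dq)$ with a finite, even measure $S\ge0$. Integrating the Fejér kernel against $S$ and using (M1) gives
$$
S(|q|\le1/r)\le Cr^{-1-\beta}. \tag{2.1}
$$

The words *almost every dispersion relation* refer to prevalence [15] in the Fréchet space of smooth even real functions. A Borel set is shy if some compactly supported probability measure vanishes on all its translates. Countable unions of shy sets are shy, and they have empty interior. Our measure is given explicitly in Section 4.1.

### 2.3 Main Theorem

Put
$$
\Delta_q(k)=\omega(k+q)-\omega(k),\qquad v(k,k')=\frac{2\omega(k)\omega(k')}{\omega(k)+\omega(k')}.
$$
On the energy shell $v=\omega$. For $\eta>0$ define a symmetric measure on pairs $(k,k')=(k,k+q)$ by
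$$
\pi_\eta=dk\,S(dq)\,v(k,k+q)^2\,\frac{2\eta}{\eta^2+\Delta_q(k)^2}.
$$

**Theorem 2.2.** *Let $d\ge2$ and let $\xi$ satisfy Assumption 2.1. For almost every dispersion relation the following holds.*

*(a) As $\eta\to0$, $\pi_\eta$ converges weakly to a measure $dk\,\nu_k(dk')$. Let $k_t$ be the jump process with rates $\nu_k$, and let $\dot x_t=\nabla\omega(k_t)/2\pi$. Denote by $\mu_t$ the distribution of $(x_t,k_t)$ started from $\delta(x)\,|\hat\psi(k)|^2dk$. This is the solution of (1.2).*

*(b) For all $\psi\in\ell_2$, $t\ge0$, $\rho>0$ and all Schwartz functions $J$,*
$$
\lim_{\varepsilon\to0}\ \varepsilon^d\sum_{|z|\le\rho/\varepsilon}\Big|\big\langle J(\cdot-\varepsilon z,\cdot),W^\varepsilon[\psi^z(t/\varepsilon)]\big\rangle-\int J^*d\mu_t\Big|^2=0 .
$$
*If $\xi$ is random, this holds with probability one.*

*(c) If $\xi$ is a stationary random field, then*
$$
\lim_{\varepsilon\to0}\mathbb E\Big|\langle J,W^\varepsilon[\psi(t/\varepsilon)]\rangle-\int J^*d\mu_t\Big|^2=0 .
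$$

*The same statements hold for the Schrödinger equation with Hamiltonian $\omega+\sqrt\varepsilon\,\xi$, with $v=1$.*

In (b) the sum over $z$ stands outside the absolute value. Hence each individual wave follows the Boltzmann equation, except for a vanishing fraction of source positions.

The theorem does not contain that of [16]. The exceptional dispersion relations depend on the medium, and we make no claim for a prescribed one, such as nearest neighbour coupling. Our couplings decay faster than any power, but not necessarily exponentially. Also, $\psi$ is independent of $\varepsilon$.

The exponent in (M3) marks a natural threshold. The layered medium $\xi_y=(-1)^{y_2}\xi'_{y_1}$, with independent signs $\xi'$, satisfies (M1) and (M2), but satisfies (M3) only with $\beta=0$. There one expects one-dimensional localization to invalidate (1.2).

Section 3 reduces the theorem to two propositions. Section 4 contains the estimates which use the medium, and Section 5 controls the evolution over short kinetic times. The loss of memory is proved in Section 6, and the collision term is identified in Section 7. Section 8 gives the examples.

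## 3 Proof of the Main Theorem

### 3.1 Periodic media and the trace

Let $H=(\omega(1+\lambda\xi)^2\omega)^{1/2}$. The field $\frac12(\omega u+iH^{-1}\omega\dot u)$ evolves with $e^{-itH}$. It differs from $\psi(t)$ by $O(\lambda)$ in norm, uniformly in $t$. So we may take $\psi(t)=e^{-itH}\psi$.

Write the square root as a contour integral and expand the resolvent. This gives $H=\omega+\lambda V+\varepsilon Y+O(\lambda^3)$, where $V$ and $Y$ are self-adjoint and
$$
V=\sum\mathsf v_{nn'}\,e_n\xi e_{n'},\qquad Y=\sum\mathsf y_{nn'n''}\,e_n\xi e_{n'}\xi e_{n''}. \tag{3.1}
$$
In Fourier space, $V$ is $\xi$ multiplied by the kernel $v$. On a compact set of dispersion relations, the suprema of the coefficients decay faster than any power. On such a set, $V$ and $Y$ are also Lipschitz functions of $\omega$ in operator norm.

The term $O(\lambda^3)$ changes the evolution up to times $C/\varepsilon$ by $O(\lambda)$, and we drop it. In the Schrödinger case $V=\xi$ and $Y=0$.

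Given $\varepsilon$, let $T=2^j$ satisfy $1\le\varepsilon T<2$. Fix a positive integer $L_0$ and put $L=L_0T$. Let $\xi^L$ be the $L$-periodic field which agrees with $\xi$ on $[-L/2,L/2)^d$. It satisfies (M1)–(M3) for $r\le L$, with a new constant. Indeed, a box splits into at most $2^d$ boxes lying in single periods, and in (M2) only $C|n|r^{d-1}$ terms change.

Every bounded $L$-periodic operator can be written as $A=\sum_qm_qA_q$, with $q\in L^{-1}\mathbb Z^d/\mathbb Z^d$ and multipliers $A_q$. The trace per site is $\tau(A)=\int A_0\,dk$. We set
$$
|A|_p=\tau\big((A^*A)^{p/2}\big)^{1/p},
$$
and $\|A\|$ denotes the operator norm. These norms obey Hölder's inequality, and $|A|_2^2=\sum_q\int|A_q|^2dk$.

Unless stated otherwise, $H$ is now built from $\xi^L$. Put
$$
\gamma_r(A)=e^{ir\omega}Ae^{-ir\omega},\qquad \mathcal U_r=e^{ir\omega}e^{-irH},\qquad \langle A\rangle_s=\frac1s\int_0^s\gamma_r(A)\,dr .
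$$
Let $A=m_qe_n$ or $A=e_nm_q$ with $|q|\le C/T$, and let $A(t)=e^{itH}Ae^{-itH}$. Then $A(t+r)=\mathcal U_r^*\gamma_r(A(t))\mathcal U_r$ and $|A(t+r)-A(t)|_2=|A(r)-A|_2$. Therefore
$$
|A(t+r)-A(t)|_2+|\gamma_r(A(t))-A(t)|_2\le C\big(|\mathcal U_r-1|_2+r/T\big). \tag{3.2}
$$

### 3.2 Two propositions

Define
$$
(\Theta_\eta f)(k)=\int S(dq)\,\frac{v(k,k+q)^2f(k+q)}{\eta+i\Delta_q(k)} .
$$

**Proposition 3.1.** *For almost every $\omega$:*

*(i) For each trigonometric polynomial $f$, $\Theta_\eta f$ has a limit $\Theta f$ in $L^1(dk)$ along $\eta=e^{-\sqrt m}$, $m\to\infty$.*

*(ii) For every $q\ne0$ and every unit vector $\theta$, the zero sets of $\Delta_q$ and of $\theta\cdot\nabla\omega$ have measure zero.*

Part (a) of the theorem follows from (i). Indeed,
$$
\int g(k)f(k')\,d\pi_\eta=\int g\,\big(\Theta_\eta f+(\Theta_\eta f^*)^*\big)\,dk ,
$$
and between consecutive values $e^{-\sqrt m}$ the density of $\pi_\eta$ changes by a factor $1+o(1)$. The limit measure is symmetric, and the total rate $\sigma(k)=\nu_k(\mathbb T^d)$ is integrable. The collision operator is
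$$
\mathcal Lf=\int\nu_k(dk')\big(f(k')-f(k)\big)=\Theta f+(\Theta f^*)^*-2f\,\mathrm{Re}\,\Theta1. \tag{3.3}
$$
By symmetry, the minimal jump process with initial density $g\le C$ has density at most $C$ at all times. Its mean number of jumps up to time $t$ is then at most $Ct\int\sigma$, so it does not explode.

**Proposition 3.2.** *For almost every $\omega$, almost surely in $\xi$, the following holds for all integers $L_0,K\ge1$. Let $q,q'\in L^{-1}\mathbb Z^d$ with $|q|,|q'|\le K/T$. Let $f=e_n$ and $g=e_{n'}$ with $|n|,|n'|\le K$, and put $B_t=e^{-itH}gm_{-q'}e^{itH}$. Then, as $\varepsilon\to0$, uniformly in $0\le t\le KT$,*
$$
\tau(B_tm_qf)-\tau(B_0m_qf)=\int_0^t\tau\big(B_sm_q(iq\cdot\nabla\omega+\varepsilon\mathcal L)f\big)\,ds+o(1), \tag{3.4}
$$
$$
|\mathcal U_t-1|_2^2\le C_\omega\,\varepsilon t+o(1). \tag{3.5}
$$
*The constant $C_\omega$ is independent of $K$ and $L_0$.*

### 3.3 Conclusion of the proof

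Part (c) follows from (b) by bounded convergence, since all terms of the sum have the same expectation.

For (b) we may assume that $\psi$ has finite support. Expand $J$ in Fourier modes and use Minkowski's inequality and dominated convergence. It then suffices to show, for fixed $p$ and $n$, that
$$
e(-\varepsilon p\cdot z)\,\big\langle\psi^z(t/\varepsilon),m_{\varepsilon p}e_n\psi^z(t/\varepsilon)\big\rangle\ \longrightarrow\ \hat\mu_t(p,n)=\int e(p\cdot x+n\cdot k)\,d\mu_t \tag{3.6}
$$
in mean square over $|z|\le\rho/\varepsilon$. Here the wave moves in the original medium.

*Step 1: periodization.* Let $\varphi$ be smooth, supported in $(-\frac12,\frac12)^d$, and equal to $1$ near the origin. By (3.1), $\varphi(y/L)$ intertwines the original and the periodized Hamiltonian up to $C/L$ in norm. Both Hamiltonians have bounded commutators with the position operators.

Replace $\xi$ by $\xi^L$, and $\varepsilon p$ by a nearest point $q\in L^{-1}\mathbb Z^d$. By Duhamel's formula, this changes the left side of (3.6) by at most $C/L_0$.

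We will let $L_0\to\infty$ at the end, and $\hat\mu_t$ is continuous in $p$. So we fix $L_0$ and pass to a subsequence along which $q/\varepsilon$ converges, calling its limit $p$ again. Put
$$
O=e^{itH/\varepsilon}m_qe_ne^{-itH/\varepsilon}.
$$
Then
$$
\langle\psi^z,O\psi^z\rangle=\sum_{q'}e(q'\cdot z)\,w_{q'},\qquad w_{q'}=\int\hat\psi(k+q')^*O_{q'}(k)\hat\psi(k)\,dk .
$$
By Parseval's identity on one period, we must prove that $w_q\to\hat\mu_t(p,n)$ and that $\sum_{q'\ne q}|w_{q'}|^2\to0$.

*Step 2: the modes $|q'|\le K/T$.* Their number is bounded. Take $g=|\hat\psi|^2$, which is a trigonometric polynomial, in the definition of $B_t$. Then
$$
w_{q'}=\tau(B_{t/\varepsilon}m_qe_n)+o(1).
$$
The functions $F^\varepsilon_s=(B_{s/\varepsilon}m_q)_0$ are bounded by $\sup g$. By (3.4) they are asymptotically equicontinuous in $s$ in the weak-$*$ topology. Every limit point satisfies, for trigonometric polynomials $f$,
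$$
\int F_tf\,dk=\int F_0f\,dk+\int_0^t\!ds\int F_s\,(ip\cdot\nabla\omega+\mathcal L)f\,dk .
$$
Here $F_0=g$ if $q'=q$, and $F_0=0$ otherwise.

This equation has at most one bounded solution. Indeed, $\mathcal L$ is symmetric and maps $L^\infty$ to $L^1$. So $\partial_tF=(ip\cdot\nabla\omega+\mathcal L)F$ in $L^1$, and
$$
\frac d{dt}\int|F|^2dk=-\iint|F(k)-F(k')|^2\,dk\,\nu_k(dk')\le0 .
$$
For $F_0=g$, Dynkin's formula shows that the density of $\int_xe(p\cdot x)\,\mu_t(dx\,dk)$ is a bounded solution. Hence $w_q\to\hat\mu_t(p,n)$, and the other $w_{q'}$ tend to zero.

*Step 3: the modes $|q'|>K/T$.* By (3.2) and (3.5),
$$
|O-\langle O\rangle_{\delta T}|_2^2\le C\delta+o(1)\qquad(0<\delta<1).
$$
The time average multiplies $O_{q'}$ by a function of modulus at most $\min(1,2/|\delta T\Delta_{q'}|)$. The Schwarz inequality gives
$$
\sum_{|q'|>K/T}|w_{q'}|^2\le C\delta+o(1)+C\sup_{|q'|>K/T}\int\min\big(1,(\delta T\Delta_{q'})^{-2}\big)\,dk .
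$$
Take any sequence with $T|q'|\to\infty$. Along a subsequence, $\Delta_{q'}/|q'|$ converges pointwise to some $\Delta_{q''}/|q''|$ or to some $\theta\cdot\nabla\omega$. By Proposition 3.1(ii) and dominated convergence, the integral tends to zero.

Letting $\varepsilon\to0$, then $K\to\infty$, and then $\delta\to0$ proves the theorem. ∎

## 4 Dispersion relation

### 4.1 The probe measure

For an even integer $N$, cut $\mathbb T^d$ into cubes with vertices in $N^{-1}\mathbb Z^d$. An *$N$-cell* $\mathfrak a$ is the union of one such cube and its reflection. For $k\in\mathfrak a$, let $\mathsf k_{\mathfrak a}(k)\in\mathbb R^d$ be the position of $\pm k$ relative to the centre of the first cube. The *core* of $\mathfrak a$ consists of its points at distance at least $N^{-2}$ from the boundary.

Fix smooth even functions $\phi_{\mathfrak a},\chi_{\mathfrak a}$ with values in $[0,1]$, whose derivatives of order $m$ are bounded by $C_mN^{2m}$, such that:

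- $\phi_{\mathfrak a}$ is supported in the interior of $\mathfrak a$ and equals $1$ on the core;
- $\chi_{\mathfrak a}$ is supported in the core and equals $1$ at distance at least $2N^{-2}$ from the boundary.

To each level $j$ we attach the scales
$$
N=2\lceil e^{j^{1/5}}\rceil,\quad M=e^{j^{1/4}},\quad h=e^{-j^{1/3}},\quad R=N\lceil e^{j^{1/2}}\rceil,\quad T=2^j .
$$
Each of $j,N,M,h^{-1},R,T$ eventually exceeds every power of its predecessor. We also set
$$
\ell=hT,\qquad \ell'=h^{1/2}T,\qquad \kappa=h^{-10}/T .
$$
The $N$-cells $\mathfrak a,\mathfrak b$ are called *coarse*. The $R$-cells $a,b$, which subdivide them, are called *fine*. Define
$$
\varpi=\sum_{|n|\le N_0}w_n\cos(2\pi n\cdot k)+\sum_{j\ge j_0}(\Xi_j+\Phi_j),
$$
$$
\Xi_j=M^{-1}\sum_{\mathfrak a}(\zeta^0_{\mathfrak a}+\zeta_{\mathfrak a}\cdot\mathsf k_{\mathfrak a})\,\phi_{\mathfrak a},\qquad \Phi_j=\kappa\sum_ag_a\phi_a .
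$$
All coefficients, at all levels, are independent of each other and of $\xi$. Their laws are as follows:

- The $w_n$ are uniform on a small interval around zero. The integer $N_0\ge2$ is fixed in Section 4.2.
- The $\zeta^0_{\mathfrak a}$ and the components of $\zeta_{\mathfrak a}$ have a fixed smooth density supported in $[-1,1]$.
- The $g_a$ are standard Gaussians conditioned on $|g_a|\le j$.

The series converges in every $C^m$, uniformly in the coefficients. Thus $\varpi$ lies in a compact subset of $C^\infty$, which can be placed in any neighbourhood of zero.

We prove that Propositions 3.1 and 3.2 hold almost surely for $\omega=\omega_0+\varpi$, whenever $\min\omega_0$ exceeds the bound on $|\varpi|$. Choose $|\varpi|\le1/m$. This shows that the exceptional set, which is Borel, has a shy intersection with $\{\min\omega>2/m\}$ for every $m$.

From now on $\mathbb E$ includes the average over $\varpi$, and $\|A\|_p=(\mathbb E|A|_p^p)^{1/p}$. We write $\xi$ for $\xi^L$, take $j$ large, and consider only times bounded by $CT$. Constants $C,c>0$ may depend on $\omega_0$, the probe, the medium, $K$ and $L_0$.

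The notation $X\prec X'$ means $X\le CM^CX'$. A quantity is *negligible* if it is $O(j^{-m})$ for every $m$, uniformly in $\varepsilon$ and in the time variables. Examples are $N^{-c}$, $M^Ch^c$, $h^{-C}R^{-c}$ and $R^CT^{-c}$.

### 4.2 Non-degeneracy

*Proof of Proposition 3.1(ii).* For a suitable $N_0$, Hermite interpolation and symmetrization show the following. Even trigonometric polynomials of degree at most $N_0$ attain all pairs of 3-jets at $k$ and $k'$, provided $\pm k,\pm k'$ are four distinct points.

Suppose $\Delta_q$ vanishes on a set of positive measure. Then its 2-jet vanishes at a density point $k$ for which $\pm k,\pm(k+q)$ are distinct. Fix all variables except $(w_n)$. The triples $((w_n),k,q)$ with this property form a submanifold of codimension $1+d+d(d+1)/2>2d$. Its projection to the $(w_n)$-space therefore has measure zero.

The same argument applies to the 2-jet of $\theta\cdot\nabla\omega$, with parameters $(k,\theta)$. ∎

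### 4.3 Two-point estimates

We have
$$
\cos2\pi n\cdot(k+q)-\cos2\pi n\cdot k=-2\sin(\pi n\cdot q)\sin(\pi n\cdot(2k+q)).
$$
Choose a coordinate vector maximizing the first sine in modulus, and one maximizing the second. If $n$ is a suitable one of these two vectors or their sum, the product has modulus at least $c|q|\,|2k+q|$. Averaging over the corresponding $w_n$ gives
$$
\mathbb P(|\Delta_q(k)|\le\eta)\le\frac{C\eta}{|q|\,|2k+q|},\qquad \mathbb E\min(s^2,\Delta_q(k)^{-2})\le\frac{Cs}{|q|\,|2k+q|}. \tag{4.1}
$$
Since $d\ge2$, the function $|2k+q|^{-1}$ belongs to $L^{3/2}(dk)$.

For a periodic field $\xi'=\sum_q\hat\xi'(q)m_q$ independent of $\omega$, put $S_{\xi'}=\sum_q\mathbb E|\hat\xi'(q)|^2\delta_q$. Time integration multiplies the $q$-component by $(e^{is\Delta_q}-1)/(i\Delta_q)$. Hence
$$
\Big\|\int_0^s\gamma_r(\xi')\,dr\Big\|_2^2\le Cs\int S_{\xi'}(dq)\min(s,|q|^{-1}). \tag{4.2}
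$$
The same bound holds when the components are multiplied by a bounded kernel, which may depend on $\omega$.

We remove the scattering within a coarse cell and near cell boundaries by setting
$$
V^\chi=\sum_{\mathfrak a\ne\mathfrak b}\chi_{\mathfrak a}V\chi_{\mathfrak b},\qquad \chi(k,k')=\sum_{\mathfrak a\ne\mathfrak b}\chi_{\mathfrak a}(k)\chi_{\mathfrak b}(k').
$$
For $|q|\ge C/N$, the set where $\chi(k,k+q)\ne1$ has measure at most $C/N$. By Hölder's inequality,
$$
\int\frac{1-\chi(k,k+q)}{|2k+q|}\,dk\le CN^{-1/3}\qquad(|q|\ge C/N). \tag{4.3}
$$

**Lemma 4.1.** *For $A=V$ and $A=V^\chi$,*
$$
\Big\|\int_0^s\gamma_r(A)\,dr\Big\|_2^2\le C\min(s,s^2).
$$
*For $A=V-V^\chi$ the bound holds with $CN^{-c}$ in place of $C$.*

*Proof.* By (M1), the measure $S_\xi$ satisfies (2.1) for $r\le L$. Therefore
$$
\int S_\xi(dq)\min(s,|q|^{-1})=\int_0^sS_\xi(|q|\le1/r)\,dr\le C .
$$
The region $|q|\le C/N$ contributes at most $CN^{-\beta}+CsL^{-1-\beta}$ to this integral. For $s\ge1$, use (4.1)–(4.3). For $s\le1$, use $\|V\|_2+\|V^\chi\|_2\le C$ and $\|V-V^\chi\|_2\le CN^{-c}$. ∎

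### 4.4 Four-point estimates

We identify a subset of $\mathbb T^d$ with the corresponding projection.

**Lemma 4.2.** *Let $r\le L/5$ be a positive integer. Let $(I_n)$ and $(I'_{n'})$ be two non-random families of disjoint sets, each set contained in two cubes of side $C/r$. Then*
$$
\mathbb E\sum_{n,n'}|I_n\,\xi\,I'_{n'}|_4^4\le Cr^{-1-\beta}.
$$

*Proof.* For disjoint projections,
$$
\sum_n|AI_n|_4^4=\sum_n|I_nA^*AI_n|_2^2\le|A|_4^4 .
$$
By this and the triangle inequality, it suffices to treat the case where both families are the grid of cubes of side $1/2r$.

Let $F(n)=\prod_i(1-|n_i|/r)_+$ and $D=(r^{-d}\sum_nF(n)e_n)^{1/2}$. Then $D(k-p)\ge c$ whenever $k$ and $p$ lie in the same grid cube. So the sum is at most
$$
Cr^{2d}\iint|D(\cdot-p)\,\xi\,D(\cdot-p')|_4^4\,dp\,dp'=Cr^{-2d}\sum_{n,n'}F(n)^2F(n')^2\operatorname*{avg}_y\,\xi_y\xi_{y+n}\xi_{y+n'}\xi_{y+n+n'} .
$$
Write the average over $y$ as an average over cubes $Q$ of side $r$, of $r^{-d}\sum_{y\in Q}$. All four sites then lie in the concentric cube $Q'$ of side $5r$.

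The function $F^2$ is positive definite with $F(0)^2=1$, hence a mixture of characters. With characters in place of the two factors $F^2$, the sum over $y,n,n'$ is the integral of a product of four shifted Fourier transforms. One of them is that of $\xi1_Q$, and three are that of $\xi1_{Q'}$. Hölder's inequality and (M3) give the bound $Cr^{-3d}r^{3d-1-\beta}$. ∎

Let $p_a$ denote the core of the fine cell $a$.

**Lemma 4.3.** *Let $f$ be a non-random multiplier with $|f|\le1$. Let $w$ be a non-random function on $[0,s]^2$ with $|w(r,r')|\le w_0(|r-r'|)\le1$. Then*
$$
\Big\|\iint w(r,r')\,\gamma_r(V^\chi)f\gamma_{r'}(V^\chi)\,dr\,dr'\Big\|_2^2\prec s\int_0^sw_0(r)\big(1+s\langle r\rangle^{-1-\beta}\big)\,dr. \tag{4.4}
$$
*If $I\subset[0,\ell]$ is an interval and $X=\lambda\int_I\gamma_r(V^\chi)\,dr$, then*
$$
\|X\|_4\prec1,\qquad \mathbb E\sum_{a,b}|p_aXp_b|_4^4\prec R^{-\beta}. \tag{4.5}
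$$
*The coefficients $\mathsf v$ may be computed from any dispersion relation in the support of the law of $\omega$, even a random one.*

*Proof.* By (3.1) and the triangle inequality, we may replace $V$ by $\xi$. Expanding the square in (4.4) produces at most $N^{4d}\prec1$ traces of the form
$$
\mathcal T=\mathbb E\,\tau\big(\xi f_1e^{is_1\omega}\,\xi f_2e^{is_2\omega}\,\xi f_3e^{is_3\omega}\,\xi f_4e^{is_4\omega}\big),\qquad s_1+s_2+s_3+s_4=0 .
$$
Here $|f_i|\le1$, and $f_i$ is supported in the core of a coarse cell $\mathfrak a_i$. Cyclically adjacent cells are different. The variable $s_1$ is the difference of the two times in the first copy of $w$. We claim that
$$
|\mathcal T|\prec\langle s_1+s_3\rangle^{-2}\big(\langle s_1\rangle^{-1-\beta}+\langle s_2\rangle^{-1-\beta}\big). \tag{4.6}
$$
Integrating over $s_1,s_2,s_3$ and one remaining time then gives (4.4).

To prove (4.6), condition on everything except the coefficients of $\Xi_j$, and put $s_i'=s_i/M$. These coefficients enter the $i$-th multiplier through the factor
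$$
\exp\big(is_i'(\zeta^0_{\mathfrak a_i}+\zeta_{\mathfrak a_i}\cdot\mathsf k_{\mathfrak a_i})\big).
$$
If $\mathfrak a_1\ne\mathfrak a_3$, each of these two cells occurs once. Averaging over their variables $\zeta^0$ gives $C\langle s_1'\rangle^{-4}\langle s_3'\rangle^{-4}$, which implies (4.6). The case $\mathfrak a_2\ne\mathfrak a_4$ is the same, because $s_2+s_4=-(s_1+s_3)$.

It remains to consider $\mathfrak a_1=\mathfrak a_3=\mathfrak a$ and $\mathfrak a_2=\mathfrak a_4=\mathfrak b$. Put $s_*=s_1'+s_3'$. Averaging over $\zeta^0_{\mathfrak a}$ gives a factor which decays faster than any power of $\langle s_*\rangle$.

For $n\in\mathbb Z^d$ define
$$
I_n=\{k\in\mathfrak a:\ s_1'\mathsf k_{\mathfrak a}\in n+[0,1)^d\},\qquad I'_n=\{k\in\mathfrak b:\ s_2'\mathsf k_{\mathfrak b}\in n+[0,1)^d\},
$$
and let $\Lambda_{nn'}=|I_n\xi I'_{n'}|_4$. Insert $I_{n_1},I'_{n_2},I_{n_3},I'_{n_4}$ into the four multipliers.

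On $I_{n_1}$ we have $s_1'\mathsf k_{\mathfrak a}=n_1+O(1)$. On $I_{n_3}$ we have $s_3'\mathsf k_{\mathfrak a}=-n_3+O(\langle s_*\rangle)$. The same holds for $\mathfrak b$. The resulting trace is therefore
$$
e^{i\zeta_{\mathfrak a}\cdot(n_1-n_3)+i\zeta_{\mathfrak b}\cdot(n_2-n_4)}\,\Psi(\zeta_{\mathfrak a},\zeta_{\mathfrak b}).
$$
By Hölder's inequality, the derivatives of $\Psi$ of order $m$ are bounded by
$$
C_m\langle s_*\rangle^m\,\Lambda_{n_1n_2}\Lambda_{n_3n_2}\Lambda_{n_3n_4}\Lambda_{n_1n_4}.
$$
Integration by parts against the smooth density of $(\zeta_{\mathfrak a},\zeta_{\mathfrak b})$ gains the factor $\langle n_1-n_3\rangle^{-d-1}\langle n_2-n_4\rangle^{-d-1}$. Bound the product of the four $\Lambda$'s by the sum of their fourth powers, and sum over the $n_i$. This yields
$$
|\mathcal T|\le C\langle s_*\rangle^{-2}\,\mathbb E\sum_{n,n'}\Lambda_{nn'}^4 .
$$
Lemma 4.2, with $r$ comparable to $1+\min(|s_1'|,|s_2'|)$, proves (4.6).

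The first bound in (4.5) follows from (4.4), since $\|X\|_4^4=\|X^2\|_2^2$. For the second, note that
$$
|p_aXp_b|_4^4=\tau(Xp_bXp_aXp_bXp_a).
$$
Only the last case above occurs. Repeat its proof with the sets $I_n\cap p_b$ and $I'_{n'}\cap p_a$, and sum over the fine cells before applying Lemma 4.2. We may now also require $r\ge R$. This gives
$$
\mathbb E\sum_{a,b}|p_aXp_b|_4^4\prec\varepsilon^2\ell\int_{[-\ell,\ell]^3}\frac{ds_1\,ds_2\,ds_3}{\langle s_1+s_3\rangle^2\,\max\big(R,\min(|s_1|,|s_2|)\big)^{1+\beta}}\prec R^{-\beta}. \qquad ∎
$$

## 5 Evolution over short kinetic times

**Lemma 5.1.** *Let $P,P'$ be self-adjoint, and let $\mathcal U,\mathcal U'$ be defined with the Hamiltonians $\omega+P$ and $\omega+P'$. Put $Z_r=\int_0^r\gamma_{r'}(P-P')\,dr'$. Suppose that, for $r\le s$,*
$$
\Big\|\int_0^r\gamma_{r'}(P')\,dr'\Big\|_2^2\le b_0^2\,\varepsilon\min(r,r^2),\qquad \|Z_r\|_2^2\le b_1^2\,\varepsilon\min(r,r^2).
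$$
*Then*
$$
\|\mathcal U_s-\mathcal U'_se^{-iZ_s}\|_1\le Cb_1(b_0+b_1)\,j^2\varepsilon s,\qquad \|\mathcal U'_s-1\|_2\le Cb_0\sqrt{j\varepsilon s}.
$$
*The lemma also holds with $|\cdot|_p$ in place of $\|\cdot\|_p$.*

*Proof.* Let $\delta(r)=\|\mathcal U_r-\mathcal U'_re^{-iZ_r}\|_1$. We have
$$
\mathcal U_{2r}=\gamma_r(\mathcal U_r)\,\mathcal U_r,\qquad Z_{2r}=Z_r+\gamma_r(Z_r),
$$
and the first identity also holds for $\mathcal U'$. Replace both factors of $\mathcal U_{2r}$ by their approximations, commute $\gamma_r(e^{-iZ_r})$ with $\mathcal U'_r$, and merge the two exponentials. For self-adjoint $A,B$ one has $\|e^{iA}e^{iB}-e^{i(A+B)}\|_1\le\frac12\|[A,B]\|_1$. Hence
$$
\delta(2r)\le2\delta(r)+2\|Z_r\|_2\,\|\mathcal U'_r-1\|_2+\|Z_r\|_2^2 .
$$
Since $\delta(r)=O(r^2)$ as $r\to0$, we may iterate over $r=2^{-m}s$, $m\ge1$.

If $P'=0$, this gives $\delta(s)\le Cb_1^2j\varepsilon s$. Apply this special case to $P'$ in place of $P$, and use $\|A\|_2^2\le\|A\|\,\|A\|_1$. This proves the second assertion. Inserting the second assertion into the recursion proves the first. ∎

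By Lemmas 4.1 and 5.1, replacing $V$ by $V^\chi$ changes $e^{-itH}$ by a negligible amount in $\|\cdot\|_1$. Until Section 7.3 we therefore work with
$$
H=\omega+P,\qquad P=\lambda V^\chi+\varepsilon Y .
$$
The first two terms of the Dyson series of $\mathcal U_s$ are
$$
D_1(s)=-i\int_0^s\gamma_r(P)\,dr,\qquad D_2(s)=-\int_0^s\!dr\int_0^r\!dr'\,\gamma_r(P)\gamma_{r'}(P).
$$
Put $\mathcal R_0=\mathcal U-1$, $\mathcal R_1=\mathcal R_0-D_1$ and $\mathcal R_2=\mathcal R_1-D_2$.

**Lemma 5.2.** *For $\varepsilon s\le1$,*
$$
\|D_1\|_4+\|\mathcal R_0\|_2\prec(\varepsilon s)^{1/2},\quad \|D_2\|_2\prec\varepsilon s,\quad \|\mathcal R_1\|_{4/3}\prec(\varepsilon s)^{3/4},\quad \|\mathcal R_2\|_1\prec(\varepsilon s)^{5/4}.
$$

*Proof.* The bounds on $D_1$ and $D_2$ follow from (4.4). By Lemma 4.1, the terms of $D_2$ which contain $Y$ are $O((\varepsilon s)^{3/2})$ in $\|\cdot\|_2$.

Lemma 5.1 gives the bound on $\mathcal R_0$, and also $\|\mathcal U-e^{D_1}\|_1\prec\varepsilon s$. Hence
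$$
\|\mathcal R_1\|_{4/3}\le C\|\mathcal U-e^{D_1}\|_1^{3/4}+\|D_1\|_4^2\prec(\varepsilon s)^{3/4}.
$$
Expanding $\mathcal U_{2s}=\gamma_s(\mathcal U_s)\,\mathcal U_s$ yields
$$
\mathcal R_2(2s)=\mathcal R_2+\gamma_s(D_1)\mathcal R_1+\gamma_s(D_2)\mathcal R_0+\gamma_s(\mathcal R_2)\,\mathcal U ,
$$
where the terms on the right are evaluated at $s$. Thus
$$
\|\mathcal R_2(2s)\|_1\le2\|\mathcal R_2(s)\|_1+CM^C(\varepsilon s)^{5/4}.
$$
Iteration proves the last bound, since $\mathcal R_2(s)=O(s^3)$ as $s\to0$. ∎

Consequently, for $\|f\|\le1$,
$$
\mathcal U^*f\mathcal U=f+(D_1^*f+fD_1)+(D_2^*f+D_1^*fD_1+fD_2)+\mathcal R,\qquad \|\mathcal R\|_1\prec(\varepsilon s)^{5/4}. \tag{5.1}
$$
Indeed, $\mathcal R=f\mathcal R_2+D_1^*f\mathcal R_1+D_2^*f\mathcal R_0+\mathcal R_2^*f\mathcal U$.

## 6 Loss of memory

In a step of length $\ell$, the first order term
$$
X=\lambda\int_0^\ell\gamma_r(V^\chi)\,dr
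$$
has size about $h^{1/2}$. It is much larger than the collision term, which has size $h$. The next lemma shows that it is uncorrelated with the past. It takes the place of Pauli's assumption.

**Lemma 6.1.** *Let $A_0,A_1,A_2$ be non-random periodic contractions, let $t\ge0$, and let $H'$ be either $H$ or $\omega$. Then*
$$
\mathbb E\,\big|\tau\big(A_1e^{-itH}A_0e^{itH'}A_2X\big)\big|\prec h^5 .
$$

*Proof. Step 1: isolating the fine variables.* By Lemma 4.1, the part $r\le j/\kappa$ of $X$ is $\prec h^5$ in $\|\cdot\|_2$. We remove it.

Write $\omega=\omega^\flat+\Phi$ with $\Phi=\Phi_j$, so that $\|\Phi\|\le j\kappa$. In $H$, $H'$ and $X$, replace $V$ and $Y$ by the operators computed from $\omega^\flat$. By the Lipschitz property after (3.1), this costs $CT\lambda j\kappa\le T^{-1/3}$.

Now $H=H^\flat+\Phi$, where $H^\flat$ is independent of $g=(g_a)$. We keep the name $X$ for the modified integral. It satisfies (4.5).

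Let $n_0=\lceil h^{-30}\rceil$, $\delta=t/n_0$ and
$$
U=\big(e^{-i\delta H^\flat}e^{-i\delta\Phi}\big)^{n_0}.
$$
Define $U'$ from $H'$ in the same way. Lemmas 4.1 and 5.1 apply to $H^\flat$, because they use only the variables $w_n$ of the probe. Since $\Phi$ commutes with $\omega^\flat$, Duhamel's formula gives
$$
\|e^{-itH}-U\|_2\le t\sup_{s\le\delta}\big\|[\Phi,e^{-isH^\flat}]\big\|_2\prec T\kappa\,n_0^{-1/2}\le h^5 .
$$
The same holds for $U'$. It remains to estimate
$$
F=\tau(A_1UA_0U'^*A_2X).
$$

Let a superscript $a$ indicate that $g_a$ has been replaced by an independent copy. Let $\mathbb E_g$ denote the average over $g$ and these copies. Each of the $n_0$ factors $e^{-i\delta\Phi}$ changes only on the cell $a$, which has measure $2R^{-d}$. Hence
$$
|U-U^a|_1+|U'-U'^a|_1\le Cn_0R^{-d}. \tag{6.1}
$$

*Step 2: the variance.* The compression of $X-X^a$ to the complement of $a$ vanishes. Thus
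$$
|X-X^a|_1\le CR^{-3d/4}\big(|X|_4+|X^a|_4\big).
$$
Together with (6.1) and Hölder's inequality, this gives
$$
|F-F^a|\le C(n_0R^{-d})^{3/4}\big(|X|_4+|X^a|_4\big).
$$
There are $R^d/2$ cells. By the Efron–Stein inequality,
$$
\mathbb E\,|F-\mathbb E_gF|^2\prec n_0^{3/2}R^{-d/2}.
$$

*Step 3: the mean.* The complement of the fine cores has measure at most $C/R$. Moreover $p_aXp_a=0$, because $V^\chi$ does not connect a coarse cell with itself. Up to an error $CR^{-1/2}|X|_2$, we therefore have
$$
F=\sum_{a\ne b}\tau\big(p_aA_1\,UA_0U'^*\,A_2p_b\cdot p_bXp_a\big).
$$
On the core of $a$ one has $\Phi=\kappa g_a$. So
$$
p_bXp_a=\int_{j/\kappa}^\ell e^{ir\kappa(g_b-g_a)}X_{ba}(r)\,dr ,
$$
where $X_{ba}(r)$ is independent of $g$ and has norm at most $C\lambda$. In the term $(a,b)$ we insert
$$
UA_0U'^*=U^bA_0U'^*+(U-U^b)A_0(U'^a)^*+(U-U^b)A_0(U'-U'^a)^*. \tag{6.2}
$$

Let $G$ be entire and bounded by $1$ in the upper half plane, and let $r\kappa\ge j$. Then
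$$
\big|\mathbb E\,e^{ir\kappa g_b}G(g_b)\big|\le Ce^{-j^2/2}. \tag{6.3}
$$
For an unconditioned Gaussian this follows by shifting the contour by $ij$. The conditioning changes the expectation by at most $Ce^{-j^2/2}$.

In the first term of (6.2), only $U'^*$ depends on $g_b$. It does so through the factors $e^{i\delta\kappa g_b\phi_b}$. Since $\phi_b\ge0$, these are contractions for $\mathrm{Im}\,g_b\ge0$, so (6.3) applies.

In the second term, only $U-U^b$ depends on $g_a$. It is entire and bounded for $\mathrm{Im}\,g_a\le0$. Thus (6.3) applies to the variable $-g_a$.

Altogether, these two terms contribute at most $CR^{2d}\lambda\ell\,e^{-j^2/2}$ to $\mathbb E_gF$.

The third term represents the histories which have visited both cells. We estimate it by Hölder's inequality with exponents $\frac83,\frac83,4$, first for the trace and then for the sum over $a,b$. By (6.1),
$$
\sum_{a,b}|p_aA_1(U-U^b)|_{8/3}^{8/3}\le C\sum_b|U-U^b|_2^2\le Cn_0 .
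$$
The same bound holds for $(U'-U'^a)^*A_2p_b$. So the third term contributes at most
$$
Cn_0^{3/4}\Big(\sum_{a,b}|p_bXp_a|_4^4\Big)^{1/4}.
$$
By (4.5), its expectation is $\prec n_0^{3/4}R^{-\beta/4}$. All errors in Steps 2 and 3 are $\prec h^5$. ∎

## 7 The collision term

### 7.1 Averaging of the second order

For $f=e_n$ define
$$
\mathcal K(f)=\varepsilon\int_0^\ell dr\int_0^rdr'\,\gamma_r(V^\chi)f\gamma_{r'}(V^\chi).
$$
By (4.4), $\|\mathcal K(f)\|_2\prec h$.

Consider a quadratic operator $A=\sum\mathsf a_{nn'n''}\,e_n\xi e_{n'}\xi e_{n''}$, with coefficients depending on $\omega$. Let
$$
\bar A=\sum\mathsf a_{nn'n''}\,\Gamma(n')\,e_{n+n'+n''}.
$$
We claim that
$$
\|\langle A\rangle_{\ell'}-\bar A\|_2\le CT^{-c}\sum\langle n'\rangle\sup_\omega|\mathsf a_{nn'n''}|. \tag{7.1}
$$
Indeed, $\xi e_n\xi=(\Gamma(n)+\xi')e_n$ with $\xi'_y=\xi_y\xi_{y+n}-\Gamma(n)$. By (M2),
$$
S_{\xi'}(|q|\le1/r)\le C\langle n\rangle^2r^{-\beta}\qquad(r\le L).
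$$
Splitting (4.2) at $|q|=\ell'^{-1/2}$ gives $\|\langle\xi'\rangle_{\ell'}\|_2^2\le C\langle n\rangle^2\ell'^{-\beta/2}$. This proves (7.1).

In particular, $\langle Y\rangle_{\ell'}-\bar Y$ is negligible in $\|\cdot\|_2$, and $\bar Y$ is a bounded multiplier.

**Lemma 7.1.** *Uniformly in $\eta\in[h^2,h]$, the quantity*
$$
\big\|(\varepsilon\ell)^{-1}\langle\mathcal K(f)\rangle_{\ell'}-\Theta_\eta f\big\|_1
$$
*is negligible.*

*Proof.* With $A_s=\gamma_s(V^\chi)fV^\chi$ we have
$$
(\varepsilon\ell)^{-1}\langle\mathcal K(f)\rangle_{\ell'}=\int_0^\ell ds\;\frac1\ell\int_0^{\ell-s}dr\;\gamma_r\big(\langle A_s\rangle_{\ell'}\big).
$$
Insert $1=(1-e^{-\eta s})+e^{-\eta s}$.

The first part equals $1/\ell'$ times an integral of the form (4.4) over $[0,2\ell']^2$, with
$$
w_0(s)=\min(1,\eta s)\,1(s\le\ell).
$$
Its squared $\|\cdot\|_2$ norm is therefore $\prec\ell/\ell'+\eta^\beta$, which is negligible.

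In the second part, $A_s$ is quadratic, and for it the sum in (7.1) is $\prec\langle s\rangle^C$. Moreover
$$
\bar A_s(k)=\int S(dq)\,(\chi v)(k,k+q)^2f(k+q)\,e^{-is\Delta_q(k)} .
$$
The second part thus equals $\int_0^\infty e^{-\eta s}\bar A_s\,ds$, up to an error $\prec\eta^{-C}T^{-c}$. This integral is $\Theta_\eta f$ with an additional factor $\chi^2$.

Finally, (4.1) gives
$$
\mathbb E\,(\eta+|\Delta_q|)^{-1}\le\frac{C|\log\eta|}{|q|\,|2k+q|}.
$$
By (2.1) and (4.3), removing $\chi^2$ costs at most $C|\log\eta|\,N^{-c}$ in $\|\cdot\|_1$. ∎

*Proof of Proposition 3.1(i).* By Lemma 7.1, $\|\Theta_\eta f-\Theta_{\eta'}f\|_1$ is negligible for $\eta,\eta'\in[h^2,h]$. These intervals overlap for consecutive levels. Summing over $j$ produces a limit $\Theta f$ with
$$
\mathbb E\int|\Theta_\eta f-\Theta f|\,dk\le C_m|\log\eta|^{-m}\qquad\text{for every }m .
$$
The Borel–Cantelli lemma gives almost sure convergence along the stated sequence. ∎

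In particular, Lemma 7.1 remains true with $\Theta f$ in place of $\Theta_\eta f$.

### 7.2 One time step

Let $B_t$ be as in Proposition 3.2, but defined with the truncated Hamiltonian. Then
$$
\tau(B_{t+\ell}m_qf)=\tau\big(B_te^{i\ell H}m_qfe^{-i\ell H}\big).
$$
By (3.1), the operator $[H,m_q]-m_q\,q\cdot\nabla\omega$ has norm $\prec T^{-3/2}$. Duhamel's formula and the bound on $\mathcal R_0$ give
$$
e^{i\ell H}m_qfe^{-i\ell H}=m_q\big(\mathcal U_\ell^*f\mathcal U_\ell+i\ell\,q\cdot\nabla\omega\,f\big),
$$
up to an error $\prec h^{3/2}$ in $\|\cdot\|_2$. By (5.1),
$$
\mathcal U_\ell^*f\mathcal U_\ell=f+i[X,f]+Z ,
$$
up to an error $\prec h^{5/4}$ in $\|\cdot\|_1$, where
$$
Z=i\varepsilon\int_0^\ell\gamma_r([Y,f])\,dr+\mathcal K(f)+\mathcal K(f^*)^*-\mathcal K(1)^*f-f\mathcal K(1).
$$

Lemma 6.1 shows that $\mathbb E|\tau(B_tm_q[X,f])|\prec h^5$.

Next, (3.2) and Lemma 5.2 imply $\|\gamma_r(B_tm_q)-B_tm_q\|_2\prec h^{1/4}$ for $|r|\le\ell'$. Also $\|Z\|_2\prec h$. Replacing $Z$ by $\langle Z\rangle_{\ell'}$ in $\tau(B_tm_qZ)$ therefore costs $\prec h^{5/4}$ in the mean.

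By Section 7.1 and (3.3), the difference $(\varepsilon\ell)^{-1}\langle Z\rangle_{\ell'}-\mathcal Lf$ is negligible in $\|\cdot\|_1$. The term with $Y$ drops out because $\bar Y$ commutes with $f$. We conclude that
$$
\mathbb E\,\Big|\tau(B_{t+\ell}m_qf)-\tau(B_tm_qf)-\ell\,\tau\big(B_tm_q(iq\cdot\nabla\omega+\varepsilon\mathcal L)f\big)\Big|
$$
is $h$ times a negligible quantity. Integrate the expression inside the absolute value over $t$ and divide by $\ell$. Use $\|B_{t+r}-B_t\|_2\prec h^{1/2}$ for $r\le\ell$ at the endpoints. This proves (3.4) with an error whose absolute value has negligible expectation.

For (3.5) we take instead $B_t=e^{-itH}e^{it\omega}$. Then
$$
\tau(B_t)=\tau(\mathcal U_t),\qquad B_{t+r}=\gamma_{-r}(\mathcal U_rB_t),\qquad |B_{t+r}-B_t|_2=|\mathcal U_r-1|_2 .
$$
So (3.2) holds for this $B_t$ as well, and $\tau(B_{t+\ell})=\tau(B_t\mathcal U_\ell)$. By Lemma 5.2,
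$$
\mathcal U_\ell=1-iX-i\varepsilon\int_0^\ell\gamma_r(Y)\,dr-\mathcal K(1),
$$
up to an error $\prec h^{5/4}$ in $\|\cdot\|_1$. The preceding argument, with $H'=\omega$ in Lemma 6.1, gives
$$
\tau(\mathcal U_t)=1-\varepsilon\int_0^t\tau\big(B_s(i\bar Y+\Theta1)\big)\,ds ,
$$
again with an error of negligible mean absolute value. Since $|\mathcal U_t-1|_2^2=2-2\,\mathrm{Re}\,\tau(\mathcal U_t)$, this yields (3.5) with
$$
C_\omega=2\|\bar Y\|+2\int|\Theta1|\,dk .
$$

### 7.3 Proof of Proposition 3.2

It remains to make the estimates hold simultaneously for all $\varepsilon$ and $t$, and to restore $V$.

At level $j$, restrict $\varepsilon T$ and $t/T$ to a grid of mesh $j^{-20}$. The number of grid points is polynomial in $j$, and the number of choices of $q,q',n,n'$ is bounded. The errors in Section 7.2 have negligible expectation. So does the $|\cdot|_1$-distance between the truncated and the original evolution, and so does its average over $[0,KT]$.

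By the Markov inequality and the Borel–Cantelli lemma, all these quantities tend to zero almost surely, uniformly on the grid.

To interpolate, define
$$
b^2=1+\sum_{s=1,2,4,\ldots\le2KT}\ \frac1s\sum_q|\hat\xi(q)|^2\int\min(s^2,\Delta_q^{-2})\,dk .
$$
The proof of Lemma 4.1 gives $\mathbb Eb^2\le Cj$. Hence, almost surely, $b^2\le j^3$ for all large $j$.

Apply Lemma 5.1, with the norms $|\cdot|_p$, to the original Hamiltonians at $\varepsilon$ and at a nearest grid value. Its hypotheses hold with $b_0=Cb$ and $b_1=Cj^{-20}b$. The two evolutions thus differ by $o(1)$ in $|\cdot|_1$, uniformly in time. The same lemma and (3.2) show that $B_t$ varies by $o(1)$ between neighbouring grid times.

Finally, $B_s$ is a contraction and $\mathcal Lf$ is a fixed integrable function. A change of $B_s$ which is $o(1)$ in $|\cdot|_1$ therefore changes $\tau(B_sm_q\mathcal Lf)$ by $o(1)$.

This proves (3.4) and (3.5) for each pair $(K,L_0)$, and hence for all pairs simultaneously. ∎

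## 8 Examples

**Quadratic phases.** Let $\vartheta$ be badly approximable, for instance $\vartheta=\sqrt2$, and let
$$
\xi_y=\cos(2\pi\vartheta|y|^2).
$$
For an interval $I$ of length at most $r$, Weyl differencing gives, uniformly in $I$ and $q$,
$$
\Big|\sum_{y\in I}e(\vartheta y^2+qy)\Big|^2\le C\sum_{|m|<r}\min\big(r,\operatorname{dist}(2\vartheta m,\mathbb Z)^{-1}\big)\le Cr\log2r .
$$
Taking products over the coordinates, and using Parseval's identity for (M3), proves (M1) and (M3) with $\beta=\frac12$.

For (M2), write
$$
2\xi_y\xi_{y+n}=\cos2\pi\vartheta(2y\cdot n+|n|^2)+\cos2\pi\vartheta(2|y|^2+2y\cdot n+|n|^2).
$$
For $n\ne0$, the sum of the first term over a box is at most $C|n|r^{d-1}$. The second term is again a Weyl sum. Thus (M2) holds with $\Gamma(n)=\frac12\delta_{n0}$, and $S=\frac12dq$. The limit equation is that of independent $\xi_y$ with variance $\frac12$.

**The Thue–Morse pattern.** For $y\ge0$, let $\mathsf t(y)$ be $-1$ raised to the sum of the binary digits of $y$. Extend it by $\mathsf t(-1-y)=\mathsf t(y)$, and put
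$$
\xi_y=\prod_{i=1}^d\mathsf t(y_i).
$$
Sums of $\mathsf t$ over intervals are bounded by $2$, which gives (M1).

On every aligned dyadic block of length $2^m$, the sequence is the same word up to a sign. The normalized autocorrelation of this word at distance $n$ changes by at most $|n|2^{-m}$ when $m$ increases by one. Cutting an interval into blocks of length about $\sqrt r$ gives (M2).

The word has the Fourier transform $\prod_{i<m}(1-e(2^iq))$. To compute its fourth moment, multiply $a+b\cos x$ by $(2-2\cos x)^2$ and keep the even frequencies. This acts on the coefficients by
$$
(a,b)\mapsto(6a-4b,\ 2a-4b),
$$
with eigenvalues $1\pm\sqrt{17}$. An interval is a union of at most two dyadic blocks of each size. So the left side of (M3) is at most $Cr^{d\log_2(1+\sqrt{17})}\le Cr^{2.36d}$, and (M3) holds with $\beta=\frac14$ for every $d\ge2$.

Here $S$ is a product of Riesz products and is purely singular continuous [2].

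**Stationary fields.** Let $\xi$ be bounded, centred and stationary, with absolutely summable covariance and fourth cumulant. Express the fourth moments through cumulants. The left sides of (M1), (M2) and (M3) are then bounded by $Cr^d$, $Cr^d$ and $Cr^{2d}$, respectively. Theorem 2.2(c) applies, with no condition on correlations of order five or higher. In particular, four-wise independence suffices.
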